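\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=.9in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bC{\mathbb C}
\def\bP{\mathbb P}\def\bG{\mathbb G}\def\bE{\mathbb E}\def\bF{\mathbb F}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cL{\mathcal L}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\fM{\mathfrak M}
\def\La{\Lambda}\def\ga{\gamma}\def\si{\sigma}\def\eps{\varepsilon}
\def\te{\theta}\def\vt{\vartheta}\def\ze{\zeta}\def\om{\omega}\def\e{\mathbf e}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\im}{Im}

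\begin{document}
\title{Wall-crossing cocycles and S-duality for toric Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
S-duality predicts that the generating series of Donaldson--Thomas invariants of two-dimensional sheaves on a Calabi--Yau threefold becomes modular after one adds a correction term for every decomposition of the support class.
We prove this prediction, in the refined form due to Alexandrov, Manschot and Pioline, for all semi-projective toric Calabi--Yau threefolds and all compact effective divisors, with any number of components and arbitrary multiplicities.
The wall-crossing formula turns the invariants into a non-abelian cocycle on an abelian variety, and we use flops to show that the class of this cocycle is modular invariant.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a Calabi--Yau threefold with a polarization $J$ and let $P$ be a compact effective divisor. Counting semistable two-dimensional sheaves with support class $P$, we obtain refined DT invariants $A(\ga)$, also known as D4-D2-D0 invariants. They are monomials in a quantum torus, which we regard as functions of a point $\tau=\tau_1+i\tau_2$ in the upper half-plane, a vector $u\in\Pic(X)\otimes\bC$ and the refinement parameter $y=\e(z)$, where $\e(x)=e^{2\pi ix}$. The S-duality conjecture \cite{VW,MSW} says that their generating series should be a Jacobi form.

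If $P$ is reducible, this cannot be literally true, because the invariants jump across walls. A precise statement was found by Alexandrov, Manschot and Pioline \cite{AP,AMP2}. One should consider the \emph{instanton generating potential}
\begin{equation}\label{eq:G}
G_P(\tau,u,z)=\sum_{\ell\ge1}\ \sum_{P_1+\dots+P_\ell=P}
E(\ga_1,\dots,\ga_\ell)\cdot A(\ga_1)\cdots A(\ga_\ell),
\end{equation}
where $\ga_i$ runs over the classes with support $P_i$. In the language of Mozgovoy \cite{Mo}, this is the action $E*A$ of a collection $E$. The terms with $\ell=1$ give the generating series of DT invariants with a Gaussian convergence factor. The other values of $E$ are generalized error functions \cite{ABMP}, see \eqref{eq:E}. The conjecture is that $G_P$ is modular. Its expected consequences include higher depth mock modularity of attractor invariants, and the attractor tree formula proved in \cite{Mo} was discovered in the course of deriving them.

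\medskip
In this paper we prove the conjecture for all toric $X$ (always assumed to be smooth and semi-projective), all rational ample $J$ and all $P$. We will see in Theorem \ref{th:main} that \eqref{eq:G} converges and that
\begin{equation}\label{eq:main}
G_P\Big(M\tau,\frac uj,\frac zj\Big)
=j^{-1}\,\nu(M)^{c_2(X)\cdot P/2}\,
\e\Big(-\frac cj\Big(\frac{P\cdot u^2}2+k(P)z^2\Big)\Big)\,G_P(\tau,u,z)
\end{equation}
for all $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\bZ)$. Here $j=c\tau+d$, the character $\nu$ is the multiplier of $\eta(\tau)^2$, and
\[k(P)=\chi(\cO_P)+|P|,\]
where $|P|$ is the number of components of $P$ counted with multiplicities. Thus $\tau_2^{-1/2}G_P$ has weight $(-\frac12,\frac12)$, as predicted in \cite{AMP2}. We always expand in powers of $z$, so that \eqref{eq:main} is an identity of formal Laurent series in $z$ whose coefficients are functions of $(\tau,u)$. Its leading term is the statement for numerical invariants (Remark \ref{rm:num}).

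\medskip
The case $P=rS$, for a single surface $S$, is rank $r$ Vafa--Witten theory. Explicit formulas and their completions were studied in many works, see for example \cite{Yo,Ma,Al,CM}. Recently Mizuno \cite{Mi} proved mock modularity, in all heights, of the closely related unrefined log Gromov--Witten series of $q$-Painlev\'e surfaces. On projective threefolds, hyperplane sections of the quintic are treated in \cite{Sh}, and there are strong numerical tests for reducible classes \cite{AFKPS}. Toda \cite{To} showed that numerical generating series change by a Jacobi form under a flop. We are not aware of an earlier proof for configurations of intersecting surfaces with arbitrary multiplicities. For such divisors the invariants are not Betti numbers of moduli of sheaves on a smooth surface, and the form $P\cdot u^2$ can have several positive directions. The conjecture for projective threefolds remains open, and we make no claim about it.

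\medskip
Our proof does not compute the invariants for $|P|>1$. The wall-crossing formula and the action of $\La=\Pic(X)$ define a non-abelian cocycle $\xi_\tau$ on the abelian variety $\La_\bC/(\La+\tau\La)$. We show that the potential depends only on the cohomology class of $\xi_\tau$. Therefore it is enough to prove that $\xi_\tau$ and $\xi_{M\tau}$ are cohomologous. Arguing by induction on $|P|$, we meet an obstruction in $H^1$ of a line bundle $\cL_P$ whose first Chern class is the form $-P\cdot u^2$. The vanishing of this obstruction is invariant under flops and open embeddings. If $P$ has several distinct components, these operations allow us to disconnect its support, and then the whole group $H^1$ vanishes. If $P=rS$ and $r\ge2$, the obstruction has to come both from $\bP^2$ and from $\bP^1\times\bP^1$, which forces it to be zero. The remaining case $r=1$ is G\"ottsche's formula.

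Several ingredients are borrowed. The potential and its integral equation are those of \cite[\S3]{AMP2}, rewritten for stacky invariants, and they go back to \cite{GMN}. The flop formula is a refined version of \cite{To} and we follow the idea of its proof. Combining blow-ups with wall-crossing is an idea of Yoshioka \cite{Yo}. Indefinite theta series \cite{Zw} were used as gauge transformations in the one-instanton approximation in \cite{AMP1}, and \cite{Mi} also derives transformation laws from an isomorphism of geometric objects attached to $\tau$ and $M\tau$.

\medskip
In \S\ref{sec:sheaves} we define the invariants and prove the wall-crossing and flop formulas. In \S\ref{sec:conv} we prove that the invariants grow subexponentially. In \S\ref{sec:cocycle} we introduce the wall-crossing cocycle and its potential. In \S\ref{sec:S} we prove S-duality and deduce a statement about vector-valued $q$-series.

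\section{Two-dimensional sheaves}\label{sec:sheaves}
\subsection{Toric threefolds and flops}\label{sec:toric}
By a \emph{toric threefold} we mean the smooth Calabi--Yau threefold $X$ associated with a regular unimodular triangulation of a convex lattice polygon $\Delta\subset\bR^2$. Its compact prime divisors are the smooth toric surfaces $D_v$, where $v$ is an interior lattice point of $\Delta$. By a \emph{divisor} we mean $P=\sum r_vD_v\ne0$ with $r_v\in\bZ_{\ge0}$, and we set $|P|=\sum r_v$. The lattice $\La=\Pic(X)$ consists of integral functions on $\Delta\cap\bZ^2$ modulo affine functions, so it does not depend on the triangulation. We have an integral quadratic form $P\cdot u^2$ on $\La$.

An extension of the triangulation to a larger polygon gives an open embedding $X\subset X'$, called an \emph{enlargement}. It exists for every lattice polygon $\Delta'\supset\Delta$. Indeed, we can add the lattice points of $\Delta'$ one at a time so that the convex hull acquires no other lattice points, joining each new point to the visible edges. This preserves regularity.

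The nef cones of all the triangulations of $\Delta$ cover the convex cone of convex functions. If the cones of $X$ and $X^+$ share a facet, then the triangulations differ by the diagonal of a unit parallelogram, and $X^+$ is the \emph{flop} of $X$ along a $(-1,-1)$-curve $C$ \cite[Ch.~15]{CLS}. In particular, any two triangulations of $\Delta$ are connected by flops. Setting $m=P\cdot C$, we have
\begin{equation}\label{eq:flop int}
(P\cdot u^2)_{X^+}=P\cdot u^2-m(C\cdot u)^2,\qquad c_2(X^+)\cdot P=c_2(X)\cdot P+2m.
\end{equation}

We say that two pairs $(X,P)$ are \emph{equivalent} if they are connected by enlargements, their inverses and flops, the multiplicities $r_v$ being fixed. A pair is \emph{split} if $P=P_1+P_2$ for divisors with disjoint supports and the form $P\cdot u^2$ is positive definite on some rational plane. For a toric del Pezzo surface $S$, let $X_S$ be the total space of its canonical bundle.

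\begin{lemma}\label{lm:reduce}
Every pair $(X,P)$ is equivalent to a split pair or to $(X_{\bP^2},r\bP^2)$.
\end{lemma}
\begin{proof}
If $P=rD_v$, we choose a polygon that contains both $\Delta$ and the triangle of $X_{\bP^2}$ centered at $v$, and extend both triangulations to it.

Otherwise choose a line which passes through two lattice points, avoids $\Delta\cap\bZ^2$, and has points $v$ with $r_v>0$ on both sides. It exists because lines through two lattice points are dense among all lines. Its intersection with $\Delta$ lies in a primitive lattice segment $I$. This segment cuts the convex hull $\Delta'$ of $\Delta\cup I$ into two lattice polygons. Extend a unimodular triangle with the edge $I$ to a regular triangulation of $\Delta'$. On the resulting threefold the parts $P_1,P_2$ of $P$ on the two sides of $I$ have disjoint supports. Represent an ample class by a piecewise linear function vanishing on $I$ and write it as $L_1+L_2$, where $L_i$ is supported on the $i$-th side. Then $L_i$ is ample on $P_i$ and trivial on the other part, hence $P\cdot u^2$ is positive definite on $\bR L_1+\bR L_2$.
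\end{proof}

\subsection{Slope stability}
All sheaves will have compact support, and \emph{pure} will mean pure of dimension two. The \emph{class} $\ga=(P,Q,n)$ of a sheaf $F$ consists of its support cycle $P$ and elements $Q\in\frac12\La^\vee$, $n\in\bZ$ such that
\[\chi(F\otimes L)=\tfrac12P\cdot L^2+Q\cdot L+n,\qquad L\in\La.\]
The Euler form is $\langle\ga,\ga'\rangle=Q\cdot P'-Q'\cdot P$. We fix a norm on $\La^\vee_\bR$.

Let $\Sigma$ be the convex set of pairs $\si=(J,B)\in\La_\bR^2$ such that $J$ is nef and $D_v\cdot J^2>0$ for all $v$. Define
\[\te_\si(\ga)=(Q+P\cdot B)\cdot J,\qquad\rho_\si(\ga)=P\cdot J^2,\qquad\mu_\si=\te_\si/\rho_\si.\]
A pure sheaf $F$ is \emph{$\si$-semistable} (respectively \emph{stable}) if $\mu_\si(F')\le\mu_\si(F)$ (respectively $<$) for all nonzero subsheaves with a smaller support cycle. Replacing $B$ by $B+tJ$ adds $t$ to all slopes. We write $\si+L=(J,B+L)$.

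Let $F$ be pure with $P=D_1+\dots+D_N$, repetitions being allowed, and let $s_i$ be the equation of $D_i$. The product $s_1\cdots s_N$ annihilates $F$ generically, hence everywhere. We obtain a filtration
\begin{equation}\label{eq:filt}
F_i=\ker(s_1\cdots s_i),\qquad F_i/F_{i-1}\hookrightarrow F(D_1+\dots+D_{i-1}),
\end{equation}
where $F_i/F_{i-1}$ is a torsion-free sheaf on $D_i$. Refining it to a filtration with rank one factors, we see that the classes $Q'$ of subsheaves $F'\subset F$ are obtained from a finite set by subtracting effective toric curves. By Dickson's lemma, finitely many subsheaves maximize $Q'\cdot J$ for all $P'$ and all nef $J$. Therefore Harder--Narasimhan (HN) filtrations exist. Moreover, for a fixed sheaf, stability is an open condition on $\si$ and semistability is a closed condition.

\begin{lemma}\label{lm:bog}
Given $P$ and a compact set $K\subset\Sigma$, there are $R,\eps>0$ such that the class $(P,Q,n)$ of any $\si$-semistable sheaf $F$, with $\si\in K$, satisfies
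\[n+\eps|Q|^2\le R(1+\mu_\si(F)^2).\]
\end{lemma}
\begin{proof}
Refine \eqref{eq:filt} using HN filtrations. By \eqref{eq:filt}, all factors $F'$ satisfy $\mu_\si(F')\le\mu_\si(F)+O(1)$. As $\mu_\si(F)$ is a weighted average of their slopes, we obtain $\mu_\si(F')=\mu_\si(F)+O(1)$. Let $F'$ have rank $r$ on a surface $S$ and let $\beta=c_1(F')-rK_S/2$, so that $Q(F')$ is the image of $\beta$. Then $|\beta\cdot J|=O(1+|\mu_\si(F)|)$. The Bogomolov inequality, which holds for real nef polarizations \cite[\S5]{GKP}, gives $\chi(F')\le\beta^2/2r+O(1)$. The Hodge index theorem on $S$ gives $\beta^2\le R'(\beta\cdot J)^2-\eps'|\beta|^2$, uniformly on $K$. It remains to add these inequalities.
\end{proof}

\begin{lemma}\label{lm:local}
Let $\ga$ be a class and $\si_0\in\Sigma$.
\begin{enumerate}
\item The $\si_0$-semistable sheaves of class $\ga$ form a bounded constructible set.
\item For $\si$ close to $\si_0$, a pure sheaf of class $\ga$ is $\si_0$-semistable if and only if all its $\si$-HN factors have $\si_0$-slope $\mu_{\si_0}(\ga)$. These factors are then $\si_0$-semistable.
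\end{enumerate}
\end{lemma}
\begin{proof}
Let $K\subset\Sigma$ be a compact convex neighborhood of $\si_0$ that contains a point $\si_1=(J_1,0)$ with $J_1$ rational and ample. The first statement is known for $\si_1$ \cite{Si}. Call a set of sheaves \emph{small} if its members have filtrations of bounded length whose factors are stable on all of $K$ and have classes in a finite set. A small set is bounded. The HN slopes of its members at the points of $K$ are bounded, hence the classes of their HN factors form a finite set by Lemma \ref{lm:bog}.

The sheaves of class $\ga$ which are semistable somewhere in $K$ form a small set. Indeed, as $K$ is connected, such a sheaf is either stable on all of $K$ or strictly semistable at some point. In the second case it is an extension of two semistable sheaves of the same slope. Their classes lie in a finite set by Lemma \ref{lm:bog}, and we apply induction on $|P|$.

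This small set is contained in the set of iterated extensions, of bounded length, of $\si_1$-semistable sheaves with finitely many classes. The latter set is constructible and again small. Its $\si_0$-unstable locus is the image of finitely many relative Quot schemes. This proves (1).

For $\si$ close to $\si_0$, strict inequalities between $\mu_{\si_0}(\ga)$ and the $\si_0$-slopes of the finitely many classes of HN subsheaves persist at $\si$. Therefore a $\si$-semistable sheaf of class $\ga$ is $\si_0$-semistable, and the $\si$-HN subsheaves of a $\si_0$-semistable sheaf have $\si_0$-slope $\mu_{\si_0}(\ga)$. Conversely, let $\ga=\sum\ga_i$, where $\ga_i$ are $\si$-semistable classes with this $\si_0$-slope. Then $|\mu_\si(\ga_i)-\mu_{\si_0}(\ga)|=O(|\si-\si_0|(1+|Q_i|))$, and Lemma \ref{lm:bog} leaves finitely many possibilities for $\ga_i$ when $\si$ is close to $\si_0$. Applying the previous argument to these classes, we see that the HN factors, and hence their extension, are $\si_0$-semistable.
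\end{proof}

\subsection{DT invariants}
The derived stack $\fM$ of sheaves on $X$ is $(-1)$-shifted symplectic \cite{BD}. An \emph{orientation}, meaning a square root of $\det\RHom(F,F)$ on $\fM_{\rm red}$, determines a motivic vanishing cycle on $\fM$ \cite{BBBJ}. Given a bounded constructible set $\mathcal Z$ of sheaves of class $\ga$, let $a(\mathcal Z)\in\bQ(y)$ be the virtual Poincar\'e polynomial of the integral of this cycle over $\mathcal Z$, with the convention $\mathbb L^{1/2}\mapsto-y$. If $\mathcal Z$ is an open, smooth and simply connected substack of dimension $d$, then $a(\mathcal Z)$ is $(-y)^{-d}$ times its virtual Poincar\'e polynomial. The order of the pole of $a(\mathcal Z)$ at $y=1$ does not exceed the maximal rank of an automorphism group. For pure sheaves it is therefore at most $|P|$.

Consider the quantum torus with the product
\begin{equation}\label{eq:torus}
x^\ga x^{\ga'}=(-y)^{\langle\ga,\ga'\rangle}x^{\ga+\ga'}.
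\end{equation}
We use the motivic Hall algebra with the subobject written on the left.

\begin{lemma}\label{lm:orient}
There are orientations, for all toric threefolds, which are preserved by tensoring with line bundles, by enlargements and by the derived equivalences associated with flops. The map $\mathcal Z\mapsto a(\mathcal Z)x^\ga$ takes Hall products to products in the quantum torus.
\end{lemma}
\begin{proof}
First, every invertible function on $\fM_{\rm red}$ is locally constant. Choose a one-parameter subgroup of the torus that contracts $\operatorname{Spec}H^0(\cO_X)$ to a point. The stack $\fM$ is covered by Quot schemes of compactly supported quotients of equivariant vector bundles. In such a scheme every orbit extends to $\mathbb A^1$, and the fixed locus is projective. Hence an invertible function takes finitely many values on it. The same argument applies to $\fM\times\fM$. We conclude that an orientation of $\fM$ or $\fM\times\fM$ is determined up to isomorphism by its underlying line bundle.

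As $X$ has a cell decomposition, the class of the diagonal in $K(X\times X)$ is a sum of external products. This gives an isomorphism of line bundles
\begin{equation}\label{eq:det}
\det\RHom(F,F')\simeq\det\RHom(F_0,F')\otimes\det\RHom(F,F'_0)
\end{equation}
for families $F,F'$ of compactly supported complexes and fixed objects $F_0,F'_0$ of the same classes. Define $\lambda(F)=\det\RHom(F_0,F)$. By \eqref{eq:det} and Serre duality, it is an orientation, defined for all such complexes. The functors in the statement preserve the line bundle $\lambda$, hence the orientation. They preserve the symplectic form up to a scalar, because a volume form on $X$ is unique up to a scalar. Therefore they preserve the vanishing cycle.

Similarly, $\lambda(F\oplus F')\simeq\lambda(F)\otimes\lambda(F')\otimes\det\RHom(F,F')$. This means that the orientation induced on $\fM\times\fM$ by the stack of extensions is the product orientation. The motivic integral identity \cite{KS,Bu} then says that the integral of the vanishing cycle over the stack of extensions $0\to F\to F''\to F'\to0$ is $\mathbb L^{\langle\ga,\ga'\rangle/2}$ times the product of its values at $F$ and $F'$. This is the last statement. The local quotient presentation required in \cite{Bu} exists because $X$ has a tilting bundle \cite{IU}. After a twist, any bounded family of sheaves lies in the stack of modules over its endomorphism algebra, which is a quotient of an affine scheme by a product of general linear groups.
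\end{proof}

We define the \emph{stacky DT invariants} $A_\si(\ga)=a_\si(\ga)x^\ga$ by applying this map to the set of $\si$-semistable sheaves. Lemma \ref{lm:local} gives the basic wall-crossing formula
\begin{equation}\label{eq:wc}
A_{\si_0}(\ga)=\sum_{\substack{\ga_1+\dots+\ga_\ell=\ga,\ \ \mu_{\si_0}(\ga_i)=\mu_{\si_0}(\ga)\\ \mu_\si(\ga_1)>\dots>\mu_\si(\ga_\ell)}}A_\si(\ga_1)\cdots A_\si(\ga_\ell)
\end{equation}
for $\si$ close to $\si_0$. We define the \emph{wall function}
\[W_\si=1+\sum_{\mu_\si(\ga)=0}A_\si(\ga).\]

\subsection{The algebra of functions}
Let us fix $N\ge1$ and discard all terms with $|P|>N$. Let $\cA$ be the algebra of sums $f=f_0+\sum_Pf_Pt^P$, where $f_0\in\bC$ and $f_P\in\cO(\La_\bC)((z))$ is a Laurent series of entire functions, with the product
\begin{equation}\label{eq:star}
ft^P\cdot gt^{P'}=f(u-zP')\,g(u+zP)\,t^{P+P'}.
\end{equation}
The elements with $f_0=1$ form a nilpotent group $\bG$. Multiplication of every $f_P$ by a character of $P$, or by $\e(P\cdot u\cdot w)$ for a fixed $w\in\La_\bC$, is an automorphism of $\cA$.

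By Riemann--Roch, $P^2\cdot L\equiv P\cdot L^2\equiv2Q\cdot L\pmod2$. Choose a symmetric integral bilinear form $s$ with $s(P,P')\equiv P^2\cdot P'\pmod2$. Setting $q=\e(\tau)$ and $y=\e(z)$, we identify
\begin{equation}\label{eq:x}
x^\ga=i^{s(P,P)}\,\e(Q\cdot P/2)\,q^{-n+c_2(X)\cdot P/24}\,\e(-Q\cdot u)\,t^P.
\end{equation}
Then \eqref{eq:star} agrees with \eqref{eq:torus}. A different choice of $s$ changes \eqref{eq:x} by a character of $P$. Until convergence is established, infinite sums of $x^\ga$ are formal series.

The lattice $\La_\tau=\La+\tau\La$ acts on $\cA$ by the automorphisms
\[(T_\om f)_P(u)=(-1)^{P\cdot L_0^2+P\cdot L^2}\,q^{-P\cdot L^2/2}\,\e(-P\cdot L\cdot u)\,f_P(u+\om),\qquad\om=L_0+\tau L.\]
We have $T_\om x^\ga=x^{\ga\otimes L}$, hence
\begin{equation}\label{eq:flow}
T_\om W_{\si+L}=W_\si.
\end{equation}
The action in degree $P$ defines a line bundle $\cL_P$ on $\La_\bC/\La_\tau$. Setting $B(u)=\im u/\tau_2$, we have an invariant norm
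\begin{equation}\label{eq:norm}
|f_P(u)|\cdot e^{\pi\tau_2P\cdot B(u)^2}.
\end{equation}
In particular, $\cL_P$ is negative along the directions in which $P\cdot u^2$ is positive.

\subsection{Flop formula}\label{sec:flop}
Let
\[\vt(x)=q^{1/12}\big(\e(x/2)-\e(-x/2)\big)\prod_{k\ge1}(1-q^k\e(x))(1-q^k\e(-x))\]
be the odd Jacobi theta function divided by $\eta$. We write $\prod_l^{(m)}$ for the product over $l=1-m,3-m,\dots,m-1$ if $m\ge0$, and for the inverse of $\prod_l^{(-m)}$ if $m<0$. Put
\[\Theta_m(x)=\prod\nolimits_l^{(m)}\vt(x+lz).\]
Let $X^+$ be the flop of $X$ along $C$. Define
\[(\Theta f)_P=\Theta_{P\cdot C}(C\cdot u)\,f_P.\]
This map respects the product \eqref{eq:star}, as $\Theta_m(x-m'z)\Theta_{m'}(x+mz)=\Theta_{m+m'}(x)$. By \eqref{eq:flop int}, it intertwines the actions $T_\om$ for $X$ and $X^+$. On $X^+$ we use the form $s^+(P,P')=s(P,P')+(P\cdot C)(P'\cdot C)$.

\begin{theorem}\label{th:flop}
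Let $\si=(J,B)$, where $J$ is a rational point in the relative interior of the common facet of the nef cones of $X$ and $X^+$. Then $W_\si^+=\Theta W_\si$.
\end{theorem}
Negative powers of $\vt$ are expanded here in $q$ and $\e(-C\cdot u)$.
\begin{proof}
The class $J$ defines a contraction $X\to Y$ of the curve $C$. The HN factors of a pure one-dimensional sheaf supported on $C$ are direct sums of the sheaves $\cO_C(k)$. Let $\cT$ be the extension closure of $\cO_C(k)$, $k<0$, and let $\mathcal W$ consist of the $\si$-semistable sheaves of slope zero and the zero sheaf. Let $\cU$ consist of the sheaves $F$ without zero-dimensional subsheaves such that
\[\te_\si(F)=0,\qquad\te_\si(F')\le0\quad\forall F'\subset F,\qquad\Hom(\cO_C,F)=0.\]
This category is closed under extensions and contains $\cT$ and $\mathcal W$. Let $\cS\subset\cU$ consist of the sheaves with $\Hom(F,\cT)=0$. We claim that in the Hall algebra
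\begin{equation}\label{eq:hall}
1_\cT*1_{\mathcal W}=1_\cU=1_\cS*1_\cT.
\end{equation}
Indeed, the maximal one-dimensional subsheaf of $F\in\cU$ lies in $\cT$ and the quotient lies in $\mathcal W$. This is the first equality. For the second one we successively pass to kernels of surjections onto nonzero objects of $\cT$. Each step subtracts a positive multiple of $C$ from $Q$ and does not decrease $n$. The one-dimensional parts of the kernels are contained in that of $F$ and have $n\le0$. Applying Lemma \ref{lm:bog} to the pure quotients, we see that the process stops. The same lemma shows that \eqref{eq:hall} has finitely many terms in every class.

The image of $1_\cT$ in the quantum torus is $\prod_{k<0}\bE(x^{[\cO_C(k)]})$, where
\[\bE(x)=\sum_{d\ge0}\frac{(-y)^{d^2}x^d}{\prod_{i=0}^{d-1}(y^{2d}-y^{2i})},\qquad\bE(y^2x)=(1-yx)\bE(x).\]
Let $m=P\cdot C$. By \eqref{eq:torus} and \eqref{eq:x}, conjugation by the $k$-th factor multiplies $x^\ga$ by
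\[\bE(y^mx)/\bE(y^{-m}x)=\prod\nolimits_l^{(m)}(1-y^lx),\qquad x=q^{-k-1}\e(-C\cdot u).\]
Therefore the image $Z$ of $1_\cS$ satisfies
\begin{equation}\label{eq:Z}
Z_P=\prod_{k\ge0}\prod\nolimits_l^{(m)}\big(1-y^lq^k\e(-C\cdot u)\big)\cdot(W_\si)_P.
\end{equation}
On $X^+$ we repeat the construction with $\cO_{C^+}(k)$, $k<-1$, and the condition $\Hom(\cO_{C^+}(-1),F)=0$. As $C^+=-C$ in $\La^\vee$, we obtain a category $\cS^+$ and
\begin{equation}\label{eq:Z+}
Z^+_P=\prod_{k\ge1}\prod\nolimits_l^{(-m)}\big(1-y^lq^k\e(C\cdot u)\big)\cdot(W^+_\si)_P.
\end{equation}

By \cite{Br,VdB}, there is a derived equivalence $\Phi$ over $Y$ which takes ${}^{-1}\!\Per(X/Y)$ to ${}^0\!\Per(X^+/Y)$ and takes line bundles of degree $0$ or $1$ on $C$ to their strict transforms. These hearts are the tilts of the categories of sheaves at the torsion-free classes $\cT$ and $\cT^+$. Their simple objects over the node are $\cO_C,\ \cO_C(-1)[1]$ and $\cO_{C^+}(-1),\ \cO_{C^+}(-2)[1]$ respectively. Thus $\cS$ and $\cS^+$ consist of the perverse sheaves which have no subobjects of finite length, satisfy $\te_\si=0$, and have $\te_\si\le0$ on all subobjects. The last condition is the same for perverse and ordinary subobjects, because they differ by complexes supported on $C$, where $\te_\si$ vanishes.

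We have $\chi(\Phi F\otimes L)=\chi(F\otimes L)$ whenever $L\cdot C\in\{0,-1\}$. Together with \eqref{eq:flop int}, this shows that $\Phi$ takes $\ga=(P,Q,n)$ to $\ga^+=(P,Q-mC/2,n)$. Hence $\Phi$ preserves $\te_\si$ and identifies $\cS$ with $\cS^+$. Finally,
\[x^{\ga^+}=q^{m/12}\e(mC\cdot u/2)\,x^\ga.\]
By Lemma \ref{lm:orient}, the same factor relates $Z_P^+$ to $Z_P$. The theorem follows from \eqref{eq:Z} and \eqref{eq:Z+}.
\end{proof}

\section{Convergence}\label{sec:conv}
Let $\|\ga\|=1+|n|+|Q|^2$. We say that a family of Laurent series in $z$, indexed by classes $\ga$, is \emph{subexponential} if each of its coefficients is $O(e^{\delta\|\ga\|})$ for every $\delta>0$. A pair $(X,P)$ is called \emph{tame} if the family $a_\si(P,Q,n)$ is subexponential, uniformly for $\si$ in compact subsets of $\Sigma$.

\begin{lemma}\label{lm:transport}
Assume that $(X,P')$ is tame whenever $|P'|<|P|$. Then $a_\si(\ga)-a_{\si'}(\ga)$, for $\ga=(P,Q,n)$, is subexponential, uniformly for $\si,\si'$ in a compact convex set $K\subset\Sigma$.
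\end{lemma}
\begin{proof}
Consider decompositions $\ga=\sum\ga_i$ into classes which are semistable and have equal slopes at some point of $K$. By Lemma \ref{lm:bog}, $\|\ga_i\|=O(\|\ga\|)$, so the number of decompositions is polynomial in $\|\ga\|$. On the segment $[\si,\si']$ the equations $\mu(\ga_i)=\mu(\ga)$ have bounded degree, hence polynomially many isolated solutions in total. By \eqref{eq:wc}, the invariant is locally constant away from these points, and each jump is a sum of polynomially many products of invariants of smaller divisors.
\end{proof}

Consider the blow-up $S_7$ of $\bP^2$ at two points, with exceptional curves $C_1,C_2$. The strict transform $C_0$ of the line through these points can be contracted to give $\bF_0=\bP^1\times\bP^1$. The functions $u_i=C_i\cdot u$ are coordinates on $\Pic(S_7)_\bC$. The line in $\bP^2$ corresponds to $u_0+u_1+u_2$, and the rulings of $\bF_0$ correspond to $u_0+u_1$ and $u_0+u_2$.

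\begin{lemma}\label{lm:theta}
Let $r\ge2$ and let $\tau$ be fixed. Consider formal Fourier series with complex coefficients
\[f=\sum_{m\in\bZ+r/2}f_m\,\e(m(u_0+u_1+u_2)),\qquad
g=\sum_{k,l\in\bZ}g_{kl}\,\e(k(u_0+u_1)+l(u_0+u_2)).\]
If $\vt(u_1)^r\vt(u_2)^rf=\vt(u_0)^rg$, then $f=g=0$.
\end{lemma}
\begin{proof}
Write $\vt(x)^r=\sum t_\alpha\e(\alpha x)$, $\alpha\in\bZ+r/2$, and let $I=\{\alpha\mid t_\alpha\ne0\}$. The assumption means that
\begin{equation}\label{eq:coeff}
f_m\,t_{k-m}\,t_{l-m}=g_{kl}\,t_{m-k-l}\qquad\forall\,m,k,l.
\end{equation}
Assume that some $f_m\ne0$. For $\alpha,\beta\in I$, taking $k=m+\alpha$ and $l=m+\beta$, we obtain $-m-\alpha-\beta\in I$. Composing two such reflections, we see that $I$ is invariant under translations by $I-I$. Hence $I$ is a coset of a subgroup $d\bZ$. The zero set of $\vt$ is nonempty and is not invariant under $x\mapsto x+1/d$ for $d\ge2$, so $d=1$. Thus all $t_\alpha$ are nonzero, and by \eqref{eq:coeff} so are all $g_{kl}$ and all $f_m$.

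Now \eqref{eq:coeff} implies
\[\frac{t_\alpha t_{\alpha+2}}{t_{\alpha+1}^2}=\frac{g_{k-1,l}\,g_{k,l-1}}{g_{kl}\,g_{k-1,l-1}},\qquad\alpha=m-k-l.\]
Varying $m$, we conclude that the left side is a constant $\e(\tau')$. As $\vt^r$ is entire, $\im\tau'>0$. Therefore $\vt(x)^r$ is a constant multiple of $\e(x)\vt(x+\tau')^r$. A function with this property has exactly one zero, counted with multiplicity, modulo $\bZ+\bZ\tau'$. This contradicts $r\ge2$. Hence $f=0$, and then $g=0$.
\end{proof}

\begin{theorem}\label{th:tame}
Every pair $(X,P)$ is tame.
\end{theorem}
\begin{proof}
We use induction on $|P|$. By Lemma \ref{lm:transport}, it is enough to obtain the bound for one stability parameter. In particular, a pair is tame if and only if its enlargement is. The same is true for flops. Indeed, Theorem \ref{th:flop}, applied to all $B+tJ$, expresses $a_\si^+(\ga)$ through the invariants $a_\si(\ga')$ of the same slope with $n'\ge n$. By Lemma \ref{lm:bog}, $\|\ga'\|=O(\|\ga\|)$. The coefficients of $\Theta_m$ are subexponential, as each order of its $z$-expansion converges for $|q|<|\e(-C\cdot u)|<1$.

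A split pair is tame, because its semistable sheaves are direct sums of semistable sheaves of equal slopes on $P_1$ and $P_2$. By Lemma \ref{lm:reduce}, it remains to consider $(X_{\bP^2},r\bP^2)$.

For $r=1$, the moduli stacks are $\operatorname{Hilb}^k(\bP^2)\times B\bC^*$. They are smooth and simply connected. G\"ottsche's formula \cite{Go} gives, for every $Q\in\bZ+\frac12$,
\begin{equation}\label{eq:go}
\sum_na_\si(\bP^2,Q,n)\,q^{Q^2/2-n-1/4}=-\frac1{\eta\,\vt(2z)}.
\end{equation}
Every order in $z$ converges for $0<|q|<1$, so the pair is tame.

Let $r\ge2$. For a toric del Pezzo surface $S$, consider $f_S=\sum_{Q,n}A_\si(rS,Q,n)$ on $X_S$. This formal Fourier series does not depend on $B$ and is invariant under all $T_\om$. Therefore it is determined by finitely many Fourier coefficients. The pair is tame if every order in $z$ of these coefficients is \emph{convergent}, meaning that it converges for all $\tau$. By Lemma \ref{lm:transport}, $f_S$ is independent of $J$ modulo series with convergent coefficients.

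If $S'\to S$ is a blow-up, then the flop of $X_{S'}$ along the exceptional curve is an enlargement of $X_S$. We apply Theorem \ref{th:flop} to $S_7\to\bF_0$ and to the two steps of $S_7\to\bP^2$. After rescaling by nonzero constants, we find that
\[\Theta_r(u_1)\Theta_r(u_2)f_{\bP^2}-\Theta_r(u_0)f_{\bF_0}\]
has convergent coefficients. Let $(f,g)$ be the lowest order of $(f_{\bP^2},f_{\bF_0})$ in $z$ which is not convergent. Then $\vt(u_1)^r\vt(u_2)^rf-\vt(u_0)^rg$ has convergent coefficients. On $T_\om$-invariant series this expression is given by a finite matrix with convergent entries. By Lemma \ref{lm:theta}, this matrix is injective for every $\tau$, so its maximal minors have no common zero. Cramer's rule implies that $(f,g)$ is convergent, a contradiction.
\end{proof}

\section{Wall-crossing cocycles}\label{sec:cocycle}
\subsection{Construction of the cocycle}
For a fixed rational $J$, the equations $\te_{(J,B)}(\ga)=0$, with $|P|\le N$, define a locally finite periodic arrangement of hyperplanes in the space of $B$.

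\begin{lemma}\label{lm:g}
There are elements $g(\si,\si')\in\bG$, for $\si,\si'\in\Sigma$, such that $g(\si,\si')g(\si',\si'')=g(\si,\si'')$ and the following conditions hold.
\begin{enumerate}
\item $T_\om g(\si+L,\si'+L)=g(\si,\si')$ for $\om=L_0+\tau L$.
\item For rational $J$, the function $B\mapsto g(\si,(J,B))$ is constant on the faces of the arrangement, and $g((J,B-tJ),(J,B+tJ))=W_{(J,B)}$ for small $t>0$.
\item If $\si,\si'$ have the same $J$, chosen as in Theorem \ref{th:flop}, then $g^+(\si,\si')=\Theta g(\si,\si')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K\subset\Sigma$ be compact and convex. By Lemma \ref{lm:bog}, for large $R$, the additive function $R|P|-n$ is comparable to $\|\ga\|$ on the classes which are semistable of slope zero somewhere in $K$. We work in the algebra generated by the corresponding monomials, modulo those for which this function exceeds some number $H$. Only polynomially many (in $H$) classes survive.

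For $\si$ close to $\si_0$, formula \eqref{eq:wc} gives a factorization
\[W_{\si_0}=W^{>}\cdot W_\si\cdot W^{<},\]
where the nonconstant terms of the three factors have $\te_\si>0$, $\te_\si=0$ and $\te_\si<0$ respectively. Such a factorization is unique. Put $g(\si_0,\si)=W^>$. Uniqueness implies $g(\si_0,\si')=g(\si_0,\si)g(\si,\si')$ for $\si'$ close to $\si$. As $K$ is simply connected, these local data extend uniquely to a multiplicative function on $K\times K$. The construction is compatible with increasing $H$ and $K$.

To compute $g(\si,\si')$, we follow the segment $[\si,\si']$ and multiply the factors $(W^>)^{\pm1}$ at the isolated zeros of the functions $\te(\ga)$. There are polynomially many of them. Thus every coefficient is a sum of polynomially many products of at most $N$ invariants. By Theorem \ref{th:tame}, the series $g(\si,\si')$ converges absolutely and locally uniformly in $(\tau,u)$, in every order of $z$. Hence it lies in $\bG$.

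Property (1) follows from \eqref{eq:flow}. Property (2) holds because $W^>=1$ when we move along a face or in the direction $-J$, while $W^>=W_{\si_0}$ in the direction $J$. If $J$ is fixed, the above factorization is governed by the sign of $P\cdot(B-B_0)\cdot J$, which depends only on $P$. Therefore it is preserved by $\Theta$, and (3) follows from Theorem \ref{th:flop}.
\end{proof}

A \emph{cocycle} is a map $\xi:\La_\tau\to\bG$ such that $\xi(\om+\om')=\xi(\om)\,T_\om\xi(\om')$. It is \emph{cohomologous} to $h\,\xi(\om)\,T_\om h^{-1}$, for $h\in\bG$. We define the \emph{wall-crossing cocycle} by
\[\xi_\tau(L_0+\tau L)=g(\si,\si-L).\]
By Lemma \ref{lm:g}, it is a cocycle and its class does not depend on $\si$.

\subsection{The potential of a cocycle}
A \emph{frame} of a cocycle $\xi$ is a family $\Gamma_p\in\bG$, $p\in\La_\bC$, which takes finitely many values on bounded sets and satisfies $\xi(\om)\,T_\om\Gamma_{p+\om}=\Gamma_p$.

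Fix a rational ample $J$ and a vector $w\in\La_\bC$. For $\ze\in\bC$, define an automorphism of $\cA$ by
\[(\kappa_\ze f)_P(u)=\exp\Big(-\frac\pi{\tau_2}\Big(\ze\,P\cdot J\cdot(u-w)+\frac{\ze^2}2P\cdot J^2\Big)\Big)f_P(u+\ze J).\]
We say that $G^w\in\cA$ is a \emph{potential} of $\xi$ at $w$ if there are a frame $\Gamma$ and an entire function $Y:\bC\to\bG$ such that
\begin{equation}\label{eq:RH}
Y(\ze)\cdot\kappa_\ze(\Gamma_{\ze J})=1-\frac{G^w}{2\pi i\ze}+o(\ze^{-1}),\qquad\ze\to\infty.
\end{equation}
All analytic conditions are understood in each order of $z$ and locally uniformly in $u$, the order of the pole in $z$ being bounded.

\begin{lemma}\label{lm:pot}
If a potential exists, then it is unique and depends only on the class of $\xi$.
\end{lemma}
\begin{proof}
Let $h_p\in\bG$ be a family which takes finitely many values on bounded sets and satisfies $T_\om h_{p+\om}=h_p$. The norm \eqref{eq:norm} of $(h_p)_P$ is bounded at the points within a fixed distance from $p$. Hence, if $p-\ze J$ is bounded, the absolute value of $(\kappa_\ze h_p)_P$ is at most
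\begin{equation}\label{eq:gauss}
\exp\Big(-\frac{\pi P\cdot J^2}{2\tau_2}\big(\operatorname{Re}\ze^2+2(\im\ze)^2\big)+O(1+|\ze|)\Big)
=\exp\Big(-\frac{\pi P\cdot J^2}{2\tau_2}|\ze|^2+O(1+|\ze|)\Big).
\end{equation}
Applying this to the ratio $h_p=\Gamma_p^{-1}\Gamma'_p$ of two frames, we see that \eqref{eq:RH} does not depend on the frame. If $Y$ and $Y'$ are two solutions, then $Y'Y^{-1}$ is entire and tends to $1$, so $Y'=Y$. Finally, $h\Gamma$ is a frame of the cocycle $h\,\xi(\om)\,T_\om h^{-1}$, and we can replace $Y$ by $Y\kappa_\ze(h)^{-1}$.
\end{proof}

Let us now define the collection that appears in \eqref{eq:G}. Given $\si=(J,B)$ and classes $\ga_1,\dots,\ga_\ell$, put
\[\te_i=\te_\si(\ga_i),\qquad\rho_i=\rho_\si(\ga_i),\qquad
d_i=P_i\cdot J\cdot\Big(\sum_{k<i}P_k-\sum_{k>i}P_k\Big),\]
\begin{equation}\label{eq:E}
E_\si(\ga_1,\dots,\ga_\ell)=\frac1{(2\pi i)^{\ell-1}}\int
\frac{\prod_k\exp\big(-\frac{\pi\rho_k}{2\tau_2}\ze_k^2-2\pi i\te_k\ze_k-\frac{\pi d_k}{\tau_2}z\ze_k\big)\,d\ze_k}
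{(\ze_1-\ze_2)\cdots(\ze_{\ell-1}-\ze_\ell)}.
\end{equation}
Each $\ze_k$ runs over a horizontal line from left to right. We take $\im\ze_k>\im\ze_{k+1}$ if $\mu_\si(\ga_k)\le\mu_\si(\ga_{k+1})$, and $\im\ze_k<\im\ze_{k+1}$ otherwise. In particular,
\begin{equation}\label{eq:E1}
E_\si(\ga)=\sqrt{2\tau_2/\rho_\si(\ga)}\cdot e^{-2\pi\tau_2\te_\si(\ga)^2/\rho_\si(\ga)}.
\end{equation}
We define $G_P(\tau,u,z)$ by \eqref{eq:G}, using $E_\si$ and $A_\si$ for $\si=(J,B(u))$. The product is computed by \eqref{eq:torus} and evaluated by \eqref{eq:x}, with $t^P$ omitted.

\begin{theorem}\label{th:pot}
The cocycle $\xi_\tau$ has a potential $G^w$ at every $w$, and it is holomorphic in $w$. The series \eqref{eq:G} converges absolutely in every order of $z$, and $G_P(\tau,u,z)=G^{\bar u}_P(u)$.
\end{theorem}
\begin{proof}
Let $\si=(J,B)$. By Lemma \ref{lm:g}, $\Gamma_p=g(\si,\si+B(p))$ is a frame. The element $\Gamma_{\ze J}$ is multiplied on the right by $W_{\si+tJ}$ when $\ze$ crosses the line $R_t=\{\im\ze=\tau_2t\}$ upwards. The values of $t$ with $W_{\si+tJ}\ne1$ are uniformly separated. By \eqref{eq:flow} and \eqref{eq:gauss}, the functions $U_t(\ze)=\kappa_\ze(W_{\si+tJ}-1)$ satisfy a uniform Gaussian bound in strips around $R_t$. The same bound holds for the sums of absolute values of their Fourier terms, as these terms are permuted by $T_\om$.

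Consider the equation
\begin{equation}\label{eq:tba}
\Psi(\ze)=1+\frac1{2\pi i}\sum_t\int_{R_t}\frac{\Psi_-(\ze')\,U_t(\ze')}{\ze'-\ze}\,d\ze',
\end{equation}
where $\Psi_-$ is the boundary value from below. We solve it by induction on $|P|$. By the Plemelj formula, the boundary value from above is $\Psi_-(1+U_t)$. Hence, at each step, $\Psi_-$ extends to a bounded holomorphic function in a strip of fixed width around $R_t$, and we can move the contour away from $\ze$. The Gaussian bound now shows that the integrals converge and are bounded, and that $\Psi$ has the asymptotic expansion \eqref{eq:RH} with
\[G^w=\sum_t\int_{R_t}\Psi_-(\ze)\,U_t(\ze)\,d\ze.\]
The function $Y=\Psi\cdot\kappa_\ze(\Gamma_{\ze J})^{-1}$ has no jumps and is therefore entire. All estimates are locally uniform in $w$.

Let us substitute the iterated equation \eqref{eq:tba} into the formula for $G^w$, choose $B=B(u)$ and $w=\bar u$, and evaluate at $u$. A class $\ga$ occurs on the line with $t=-\mu_\si(\ga)$, which gives the contours in \eqref{eq:E}. By \eqref{eq:star}, the $i$-th factor of a product is evaluated at $u+z(\sum_{k<i}P_k-\sum_{k>i}P_k)$. As $u-\bar u=2i\tau_2B$, we obtain the integrand of \eqref{eq:E}.
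\end{proof}

\subsection{Abelian cocycles}
Additive cocycles with values in $\cO(\La_\bC)t^P$, modulo coboundaries, form the group $H^1(\cL_P)$, because $\La_\bC$ is Stein. Let $V_P$ be the space of formal Fourier series $f=\sum f_Q\e(-Q\cdot u)$, $f_Q\in\bC$, which are invariant under the action of $T_\om$ in degree $P$. Let $f_\si$ be the sum of the terms of $f$ with $\te_\si>0$.

\begin{lemma}\label{lm:abel}
Assume that $P\cdot u^2$ is non-degenerate with one positive direction. For $f\in V_P$, let $[f]$ be the class of the cocycle $L_0+\tau L\mapsto f_{\si-L}-f_\si$. Then $[f]$ does not depend on $\si$, and we obtain an isomorphism $V_P\simeq H^1(\cL_P)$. A class is zero if its potential satisfies $G^{\bar u}(u)=0$ for all $u$.
\end{lemma}
\begin{proof}
Invariance implies that $f_Q=O(|q|^{-Q^2/2})$, where $Q^2$ is the inverse quadratic form. Every $Q$ that occurs in $f_{\si'}-f_\si$ satisfies $\te_{\si''}=0$ for some $\si''\in[\si,\si']$, hence $-Q^2\ge\eps|Q|^2-R$. Thus $f_{\si'}-f_\si$ is entire. It follows that the cocycle is well defined and its class is independent of $\si$.

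The proof of Theorem \ref{th:pot}, applied to the square-zero algebra concentrated in degree $P$, shows that this cocycle has the potential
\[G^{\bar u}(u)=\sum_QE_{(J,B(u))}(P,Q)\,f_Q\,\e(-Q\cdot u).\]
By \eqref{eq:E1}, it vanishes identically only for $f=0$. Hence $f\mapsto[f]$ is injective. Both spaces have dimension $|\det(P\cdot u^2)|$, the second one by the index theorem for line bundles on abelian varieties \cite[\S16]{Mu}.
\end{proof}

\section{Applications to S-duality}\label{sec:S}
\subsection{Modularity of the cocycle}
Let $M\in SL_2(\bZ)$ and $j=c\tau+d$. Define
\[(M^*f)_P(u,z)=\nu(M)^{-c_2(X)\cdot P/2}\,\e\Big(\frac cj\Big(\frac{P\cdot u^2}2+k(P)z^2\Big)\Big)f_P\Big(\frac uj,\frac zj\Big).\]
Note that $c_2(X)\cdot P=12\chi(\cO_P)-2P^3$ is even. The map $M^*$ respects the product \eqref{eq:star}, because $k(P)-P^3/6$ is linear in $P$ and
\[\frac{P\cdot(u-zP')^2+P'\cdot(u+zP)^2}2+\frac{P^3+P'^3}6z^2=\frac{(P+P')\cdot u^2}2+\frac{(P+P')^3}6z^2.\]
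Recall that
\begin{equation}\label{eq:vt}
\vt(M\tau,x/j)=\nu(M)\,\e(cx^2/2j)\,\vt(\tau,x).
\end{equation}
The form $P\cdot u^2$ is an integral combination of squares of integral linear forms, so $T_\om$ acts by the factor of automorphy of a product of functions $\vt^{\pm1}$. Hence $M^*T_{\om/j}=T_\om M^*$, where the left side refers to $M\tau$. We obtain a cocycle on $\La_\tau$,
\[\xi'_\tau(\om)=M^*\xi_{M\tau}(\om/j).\]
The map $M^*$ also commutes with the flop transformation $\Theta$. This follows from \eqref{eq:vt} and \eqref{eq:flop int}, as $\frac12\sum l^2=(m^3-m)/6$ for $l=1-m,3-m,\dots,m-1$, and $k(P)$ decreases by $(m^3-m)/6$ under the flop.

\begin{lemma}\label{lm:cov}
The potential of $\xi'_\tau$ at $w$ is $j\,M^*G^{w/\bar\jmath}$, where $G^{w/\bar\jmath}$ is the potential of $\xi_{M\tau}$.
\end{lemma}
\begin{proof}
If $\Gamma$ is a frame of $\xi_{M\tau}$, then $M^*\Gamma_{p/j}$ is a frame of $\xi'_\tau$. Using $\im M\tau=\tau_2/|j|^2$ and $\bar\jmath/j=1-2ic\tau_2/j$, we obtain $\kappa_\ze M^*=M^*\kappa_{\ze/j}$, where the right side refers to $(M\tau,w/\bar\jmath)$. It remains to apply $M^*$ to \eqref{eq:RH} at the point $\ze/j$.
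\end{proof}

\begin{theorem}\label{th:cocycle}
For every toric threefold and all $N$, $M$, $\tau$, the cocycles $\xi_\tau$ and $\xi'_\tau$ are cohomologous.
\end{theorem}
\begin{proof}
For every flop, consider also the subalgebra $\cA^0=\{f\in\cA\mid\Theta f\in\cA^+\}$ and its group $\bG^0$. Its degree $P$ part is that of $\cA$ if $P\cdot C\ge0$, and is identified by $\Theta$ with that of $\cA^+$ if $P\cdot C\le0$. Choosing $\si$ as in Theorem \ref{th:flop}, we see from Lemma \ref{lm:g} that $\xi_\tau,\xi'_\tau$ take values in $\bG^0$ and that $\Theta$ sends them to the cocycles of $X^+$. We prove the theorem for all the groups $\bG$ and $\bG^0$ simultaneously, by induction on $N$.

\emph{The obstruction.}
By induction, there is $h$ such that $\xi'_\tau(\om)-h\,\xi_\tau(\om)\,T_\om h^{-1}$ is concentrated in degrees $|P|=N$. This difference is an additive cocycle. It defines classes
\[o(X,P)\in H^1(\cL_P)((z)),\qquad|P|=N,\]
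and we have to show that they vanish. The bundles $\cL_{P'}$ have no sections, as they are negative on the elliptic curves in an ample direction. Hence $h$ is unique in degrees below $N$, and the classes do not depend on $h$ or $\si$. The same construction applies to $\bG^0$.

\emph{Enlargements.}
For an enlargement $X\subset X'$, the class $o(X',P)$ is the pullback of $o(X,P)$ along the map induced by $\Pic X'\to\Pic X$. This map has a section, so the two classes vanish simultaneously.

\emph{Flops.}
Interchanging $X$ and $X^+$ if necessary, assume that $m=P\cdot C\ge0$. The obstruction for $\bG^0$ is then equal to $o(X,P)$. Applying $\Theta$, we obtain
\begin{equation}\label{eq:obs}
o(X^+,P)=\Theta_m(C\cdot u)\,o(X,P).
\end{equation}
The zero divisor $D$ of $\vt(C\cdot u)$ is covered by elliptic curves in the direction of the class $J$ from Theorem \ref{th:flop}. All the bundles $\cL_P(kD)$ are negative on these curves, hence their restrictions to $D$ have no sections. Therefore the maps $H^1(\cL_P((k-1)D))\to H^1(\cL_P(kD))$ are injective. Considering the lowest order in $z$, we conclude that the two classes in \eqref{eq:obs} vanish simultaneously.

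It is now enough to treat the pairs in Lemma \ref{lm:reduce}.

\emph{Split pairs.}
The bundle $\cL_P$ is anti-ample on all translates of an abelian surface. Its restrictions to them have $H^0=H^1=0$. By the Leray spectral sequence, $H^1(\cL_P)=0$.

\emph{Rank $r\ge2$.}
For a toric del Pezzo surface $S$, Lemma \ref{lm:abel} allows us to write $o(X_S,rS)=[o_S]$ for a unique $o_S\in V_{rS}((z))$. Consider a blow-up $S'\to S$ with the exceptional curve $C$. If $J$ is pulled back from $S$, then multiplication by $\Theta_r(C\cdot u)$ commutes with the truncation $f\mapsto f_\si$. Hence \eqref{eq:obs} gives $o_{S'}=\Theta_r(C\cdot u)\,o_S$, up to a nonzero constant. Computing $o_{S_7}$ in two ways and rescaling, we obtain
\[\Theta_r(u_1)\Theta_r(u_2)\,o_{\bP^2}=\Theta_r(u_0)\,o_{\bF_0}.\]
Lemma \ref{lm:theta}, applied to the lowest order in $z$, shows that $o_{\bP^2}=0$.

\emph{Rank one.}
Here $N=1$, the group is abelian and the potential is additive. By Lemmas \ref{lm:abel} and \ref{lm:cov}, it is enough to verify \eqref{eq:main} for $P=\bP^2$. We have $P\cdot u^2=u^2$, $c_2(X)\cdot P=-6$ and $k(P)=2$. By \eqref{eq:go}, \eqref{eq:E1} and the Jacobi triple product, $G_P$ is a constant multiple of
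\[\frac{\sqrt{\tau_2}}{\eta\,\vt(2z)}\sum_{Q\in\bZ+\frac12}\e(-3Q/2)\,q^{-Q^2/2}\,\e(-Qu)\,e^{-2\pi\tau_2(Q+B(u))^2},\]
and hence of
\[\frac{\sqrt{\tau_2}\,|\eta|^2\cdot e^{-2\pi\tau_2B(u)^2}|\vt(u)|^2}{\eta^2\,\vt(u)\,\vt(2z)}.\]
The numerator is modular invariant, and \eqref{eq:vt} gives exactly \eqref{eq:main}.
\end{proof}

\begin{theorem}[S-duality]\label{th:main}
Let $X$ be a toric Calabi--Yau threefold, $J$ be a rational ample class and $P$ be any compact effective divisor. Then the potential $G_P(\tau,u,z)$ converges for all $\tau$ and $u$, in every order of $z$. It is real-analytic in $u$, invariant under the operators $T_\om$, and satisfies \eqref{eq:main} for all $M\in SL_2(\bZ)$.
\end{theorem}
\begin{proof}
Convergence and analyticity follow from Theorem \ref{th:pot}. The operator $T_\om$ permutes the terms of \eqref{eq:G}, replacing $\ga_i$ by $\ga_i\otimes L$. By Theorem \ref{th:cocycle} and Lemma \ref{lm:pot}, the cocycles $\xi_\tau$ and $\xi'_\tau$ have the same potential. Using Lemma \ref{lm:cov} with $w=\bar u$, we obtain \eqref{eq:main}.
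\end{proof}

\begin{remark}\label{rm:num}
By the no-pole theorem \cite{Jo}, $\log W_\si$ has a simple pole in $z$, and its residue is the generating series of numerical DT invariants. The elements of $\cA$ with at most a simple pole form a Lie algebra, because \eqref{eq:star} is commutative modulo $z$. Solving the jump problem of Theorem \ref{th:pot} for $\log\Psi$, degree by degree, we see that $G_P$ has at most a simple pole and that its residue involves only numerical invariants. By \eqref{eq:main}, this residue divided by $\sqrt{\tau_2}$ has weight $(-\frac32,\frac12)$, the weight predicted in \cite{AP}.
\end{remark}

\subsection{Vector-valued series}
Assume that $P\cdot u^2$ has signature $(1,b-1)$, where $b=\operatorname{rk}\La$. No assumption is made on smaller divisors. Define $B_Q\in\La_\bR$ by $Q+P\cdot B_Q=0$, which is the attractor value of the $B$-field, and put
\[h_Q(\tau,z)=\sum_na_{(J,B_Q)}(P,Q,n)\,q^{Q^2/2-n+c_2(X)\cdot P/24}.\]
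This series is holomorphic in $\tau$ by Theorem \ref{th:tame}, and it depends only on $Q$ modulo $P\cdot\La$. Consider the Siegel theta functions
\[Z_Q(\tau,u)=i^{s(P,P)}\sum_{Q'\in Q+P\cdot\La}\e(Q'\cdot P/2)\,q^{-Q'^2/2}\,\e(-Q'\cdot u)\,E_{(J,B(u))}(P,Q').\]
By Poisson summation, the vector $(\tau_2^{-1/2}Z_Q)_Q$ transforms with weight $(\frac{b-1}2,\frac12)$ under a unitary Weil representation $\varrho$.

\begin{corollary}
The vector $(h_Q)$ has a completion $(\widehat h_Q)$ which transforms as a Jacobi form of weight $-b/2$ and index $-\chi(\cO_P)-|P|$, with the multiplier $\nu^{c_2(X)\cdot P/2}\varrho^\vee$. The difference $\widehat h_Q-h_Q$ is a series in products of at least two invariants of smaller divisors.
\end{corollary}
\begin{proof}
The functions $Z_Q$ are smooth sections of $\cL_P$, orthogonal and of equal length for the metric \eqref{eq:norm}. Let $\sum\widehat h_QZ_Q$ be the orthogonal projection of $G_P$ to their span. Modular transformations in $u$ preserve the metric and this span. Hence the transformation law follows from \eqref{eq:main}. By \eqref{eq:wc}, the difference $a_{(J,B)}(\ga)-a_{(J,B_Q)}(\ga)$ is a sum of products of invariants of smaller divisors. The same is therefore true for $G_P-\sum h_QZ_Q$ and for its projection.
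\end{proof}

For $P=rS$, the weight and the index are those conjectured in \cite{AMP2}. We have not compared the correction terms with the sums over trees given there.

\begin{example}
Let $X$ be the crepant resolution of $\bC^3/\bZ_5$ with weights $(1,1,3)$. Its compact divisors $D_1=\bP^2$ and $D_2=\bF_3$ meet along a line. Let $u_1$ and $u_2$ be the degrees of $u$ on this line and on a fiber of $\bF_3$. For $P=r_1D_1+r_2D_2$, we have
\[P\cdot u^2=r_1u_1^2+2r_2u_1u_2+3r_2u_2^2.\]
If $r_2>3r_1$, the signature is $(1,1)$ and the series $h_Q$ have completions of weight $-1$. If $0<r_2<3r_1$, the form is positive definite and the series $Z_Q$ diverge. Theorem \ref{th:main} applies in both cases.
\end{example}

\end{document}
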